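\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\Gr}{\mathcal G}
\newcommand{\neb}{\mathcal N}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title{Hyperbolic $3$--manifold groups in word-hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental group of every closed hyperbolic $3$--manifold is virtually a quasiconvex subgroup of a word-hyperbolic right-angled Coxeter group. This answers a question of Agol. The proof cuts a finite cover along widely spaced surfaces, models each piece on the tiling of $\HH^3$ by right-angled dodecahedra, and reconciles the models along the cuts. As a corollary, every such group virtually acts geometrically on a CAT(0) cube complex whose vertex links have no squares.
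\end{abstract}

\maketitle

\section{Introduction}

A \emph{square} in a simple graph is an induced cycle of length four. The \emph{right-angled Coxeter group} $W(\Gr)$ of a finite graph $\Gr$ is generated by one involution for each vertex, subject to the relations that adjacent vertices commute. It is word-hyperbolic exactly when $\Gr$ has no squares \cite{Moussong}. Our main result places all closed hyperbolic $3$--manifold groups, up to finite index, inside groups of this kind.

\begin{theorem}\label{Thm:Main}
Let $M$ be a closed hyperbolic $3$--manifold. Then a finite index subgroup of $\pi_1M$ embeds as a quasiconvex subgroup of a word-hyperbolic right-angled Coxeter group.
\end{theorem}

Agol asked whether closed hyperbolic $3$--manifold groups virtually embed in word-hyperbolic reflection groups \cite[Problem 4.1]{Problems}. Theorem~\ref{Thm:Main} gives a positive answer, in which the reflection group is also right-angled and the embedding is quasiconvex.

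Without the requirement that the Coxeter group be hyperbolic, the theorem is due to Agol \cite{Agol}, building on Kahn--Markovic \cite{KM}, Bergeron--Wise \cite{BW}, Haglund--Wise \cite{HW} and Wise \cite{Wise}. In that work, $\Gr$ records which pairs in a filling family of quasi-Fuchsian surfaces cross. If two disjoint surfaces in $\HH^3$ both cross two other disjoint surfaces, they form a square that no finite cover removes. Hyperbolic targets were known for special manifolds, such as those commensurable with a compact reflection orbifold, and the arithmetic manifolds whose groups Agol, Long and Reid virtually embedded in the reflection group of the $120$--cell \cite{ALR}.

We remove the squares by thickening the surfaces. Say that sets $D_1,\dots,D_4$ \emph{form a square} if $D_i\cap D_{i+1}\neq\emptyset$ for all $i$ modulo $4$, while $D_1\cap D_3=D_2\cap D_4=\emptyset$.

\begin{theorem}\label{Thm:Thicken}
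Let $M=\HH^3/\Gamma$ be a closed hyperbolic $3$--manifold. There are a finite index subgroup $\Gamma'\le\Gamma$, a number $R$, and a $\Gamma'$--equivariant rule that assigns to each nonempty closed convex set $Q\subset\HH^3$ a set $D(Q)$, with the following properties.
\begin{enumerate}
\item $D(Q)$ contains $Q$ and lies in the $R$--neighborhood of $Q$.
\item No four of the sets $D(Q)$ form a square.
\end{enumerate}
\end{theorem}

\subsection{An application to cube complexes}
Haglund proved that a quasiconvex subgroup of a hyperbolic right-angled Coxeter group is a virtual retract, and that it acts cocompactly on a convex subcomplex of the Davis complex \cite{Haglund}. Links in a convex subcomplex are full subcomplexes of the ambient links. Hence Theorem~\ref{Thm:Main} has the following consequence.

\begin{corollary}
Every closed hyperbolic $3$--manifold has a finite cover that is homotopy equivalent to a compact non-positively curved cube complex with no squares in its vertex links. The fundamental group of this cover is a virtual retract of a word-hyperbolic right-angled Coxeter group.
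\end{corollary}

This condition on links is Gromov's criterion for a cube complex to be locally CAT$(-1)$ when its cubes are made small, regular and hyperbolic \cite{Gromov}.

\subsection{Proof outline and organization}
Let $\Lambda$ be the orientation-preserving subgroup of the reflection group of the right-angled dodecahedron. If $\Gamma\le\Lambda$, then Theorem~\ref{Thm:Thicken} holds with $D(Q)$ equal to the smallest polyhedron that contains $Q$ and is cut out by mirrors. We check this in Section~\ref{Sec:Background}. By Mostow rigidity, a general $\Gamma$ does not virtually embed in $\Lambda$. Its quasiconvex subgroups of infinite index do, with uniform control.

\begin{theorem}\label{Thm:Chart}
Let $A\le\Gamma$ be quasiconvex and of infinite index, and let $U\subset\HH^3$ be a closed convex set on which $A$ acts cocompactly. Then there are a finite index subgroup $A'\le A$, a homomorphism $\rho\colon A'\to\Lambda$, and a $\rho$--equivariant $2$--bilipschitz embedding $\varphi\colon U\to\HH^3$. The image of each geodesic segment is within Hausdorff distance $1$ of the geodesic with the same endpoints.
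\end{theorem}

For free groups this is essentially due to Bowen \cite{Bowen}. The Ehrenpreis conjecture, proved by Kahn and Markovic \cite{Ehrenpreis}, is a two-dimensional relative. To prove Theorem~\ref{Thm:Chart}, we virtually split $A$ as an HNN extension of a free group. We approximate the edge group first, and extend the approximation by solving linear gluing equations. Section~\ref{Sec:Sheets} constructs an approximate solution, using a theorem of Jaikin-Zapirain \cite{JZ}. Section~\ref{Sec:Charts} deduces that there is an exact one.

In Section~\ref{Sec:Thicken}, we cut a finite cover of $M$ along the boundary of a wide collar about a quasi-Fuchsian surface. Theorem~\ref{Thm:Chart} supplies a dodecahedral tiling of each piece, and these tilings do not match. However, convex sets can be enlarged so that any two which come near the same point of a cut must intersect. Then no square is located near a cut, and the mismatch does no harm. Forming a convex envelope from a set and the members of a fixed family that meet it is a technique of Cooper--Long \cite{CL} and Cooper--Futer \cite{CF}, who apply it to Dehn filling tubes.

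Section~\ref{Sec:Coxeter} derives Theorem~\ref{Thm:Main} from Theorem~\ref{Thm:Thicken}, using work of Groves and Manning \cite{GM} to pass from an infinite graph to a finite one.

\section{Background}\label{Sec:Background}

This section fixes notation and records some elementary geometry. We may assume that $M$ is orientable, so that $\Gamma$ lies in $G=\mathrm{PSL}_2(\CC)$. We write $\g$ for the complex Lie algebra of $G$, and $\neb_r$ for a closed $r$--neighborhood.

\subsection{Subgroups of $\Gamma$}
The \emph{height} of a finite family of subgroups $Q_i$ is the largest number of distinct cosets $gQ_i$ for which the conjugates $gQ_ig^{-1}$ have infinite intersection. We use the following theorems.
\begin{enumerate}[(B1)]
\item $\Gamma$ contains a closed quasi-Fuchsian surface group \cite{KM}, and acts freely and cocompactly on a CAT(0) cube complex \cite{BW}.
\item $\Gamma$ is virtually compact special, its finitely generated subgroups are separable, and $M$ virtually fibers over the circle \cite{Agol}.
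\item Double cosets of quasiconvex subgroups of $\Gamma$ are closed in the profinite topology \cite{Minasyan}.
\item A finitely generated subgroup of infinite index in a fiber group is quasiconvex \cite{SS}. Quasiconvex subgroups have finite height \cite{GMRS}.
\end{enumerate}

\subsection{Squares are local}
Recall that the convex hull of a $c$--quasiconvex subset of $\HH^3$ lies within a distance of the set that depends only on $c$. If $Q$ is closed and convex, then $d(\cdot,Q)$ is a convex function. Nearest point projection to $Q$ shrinks paths at distance at least $s$ from $Q$ by a factor of at least $\cosh s$. Also, for each $c$ there is $\ell(c)$ with the following property.
\begin{enumerate}
\item[$(*)$] If both ends of a geodesic segment lie in $\neb_c(Q)$, then its points at distance at least $\ell(c)$ from both ends lie in $\neb_1(Q)$.
\end{enumerate}

\begin{lemma}\label{Lem:Local}
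For every $\kappa$ there is $L$ such that the following holds. Suppose that $D_1,\dots,D_4$ form a square, and that $\neb_1(Q_i)\subset D_i\subset\neb_\kappa(Q_i)$ for closed convex sets $Q_i$. Then some ball of radius $L$ meets all four sets $D_i\cap D_{i+1}$.
\end{lemma}

\begin{proof}
Choose $p_i\in D_i\cap D_{i+1}$, so that $[p_{i-1},p_i]\subset\neb_\kappa(Q_i)$. The quadrilateral $p_1p_2p_3p_4$ is uniformly close to a tree with a central segment $[x,x']$, possibly degenerate. Some pair of opposite sides passes near both $x$ and $x'$, and each remaining side passes near one of them. Opposite sets $D_i$ are disjoint, so $(*)$ bounds $d(x,x')$ in terms of $\kappa$. Thus $x$ is within some $c=c(\kappa)\ge\kappa$ of every $Q_i$. By $(*)$ again, $[x,p_i]$ meets $D_i\cap D_{i+1}$ within distance $2\ell(c)$ of $x$.
\end{proof}

\subsection{Dodecahedral polyhedra}
A \emph{mirror} is a reflection plane of the dodecahedral tiling. A \emph{polyhedron} is any intersection of closed half-spaces bounded by mirrors. It may have empty interior. Let $P(S)$ be the smallest polyhedron containing $S$. The first part of the next lemma goes back to Scott \cite{Scott}; see also \cite{ALR}.

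\begin{lemma}\label{Lem:Poly}
Polyhedra have the following properties.
\begin{enumerate}
\item There is $\kappa_0$ such that $P(S)\subset\neb_{\kappa_0}(S)$ for every $1$--quasiconvex set $S$.
\item If $P\cap P'\neq\emptyset$, then $d(y,P\cap P')\le\sqrt2\max\{d(y,P),d(y,P')\}$ for all $y$.
\item No four polyhedra form a square.
\end{enumerate}
\end{lemma}

\begin{proof}
Every geodesic ray crosses a mirror transversely at positive time. By cocompactness there is $s$ such that, for every ray, some mirror strictly separates the initial point from the half-space beyond the perpendicular plane at time $s$. If $y$ is at distance at least $s$ from the closed convex hull of $S$, apply this to the ray from $y$ through the nearest point of the hull. This proves (1).

The mirrors through any point $p$ are pairwise orthogonal. So in suitable orthonormal coordinates, the tangent cone at $p$ of every polyhedron containing $p$ is a product of factors $\{0\}$, $\RR_{\ge0}$, $\RR_{\le0}$ and $\RR$.

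For (2), let $p\ne y$ be the point of $P\cap P'$ nearest to $y$, and let $a$ be the unit vector at $p$ pointing to $y$. No nonzero coordinate component of $a$ lies in both tangent cones. Hence the squared distances from $a$ to the two cones sum to at least $1$. One of the convex functions $d(\cdot,P)$ and $d(\cdot,P')$ therefore has slope at least $1/\sqrt2$ along $[p,y]$.

For (3), suppose that $P_1,\dots,P_4$ form a square. After intersecting with a large compact polyhedron, we can choose $p_i\in P_i\cap P_{i+1}$ to minimize the perimeter of $p_1p_2p_3p_4$. These points are distinct. If the angle at $p_i$ were acute, some coordinate would have the same nonzero sign on both sides issuing from $p_i$. Moving $p_i$ in that coordinate direction would keep it in $P_i\cap P_{i+1}$ and shorten both sides. So all four angles are at least $\pi/2$. But a quadrilateral in $\HH^3$ has angle sum less than $2\pi$ unless it lies in a line, and then it has an angle equal to $0$.
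\end{proof}

Set $\Omega=\Lambda\backslash G$. This is a closed connected manifold, which we equip with a metric that lifts to a left-invariant one, and with Haar probability measure. Each right translation is Lipschitz and preserves the measure. The group $\Lambda$ is generated by half-turns about the edges of a dodecahedron, and $\pi_1G=\ZZ/2$. Thus \emph{$H_1(\Omega;\ZZ)$ is finite}.

\section{Sheets and their relative motions}\label{Sec:Sheets}

Fix $A$ as in Theorem~\ref{Thm:Chart}. This section splits a finite index subgroup of $A$ over a free group, in such a way that the cosets of the edge group can be displaced relative to one another. The outcome is Proposition~\ref{Prop:Density}.

\subsection{A long HNN extension}
A finitely generated subgroup $H$ of a free group is \emph{strictly compressed} if every subgroup properly containing $H$ has larger rank.

\begin{lemma}\label{Lem:HNN}
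Some finite index subgroup $A_0\le A$ is either free, or an HNN extension of a finitely generated free group $F$, with stable letter $t$ and nontrivial finitely generated edge groups $E$ and $E'=tEt^{-1}$, such that
\[
H=E*zE'z^{-1}\quad\text{is strictly compressed in}\quad F^+=F*\langle z\rangle .
\]
\end{lemma}

\begin{proof}
By (B2), we may assume that $A$ lies in the group of a fibered cover. The limit set of $A$ is not the whole sphere, so $A$ meets the fiber group in a subgroup of infinite index, which is free. Thus $A$ is free or free-by-cyclic. In the second case we use Linton's refinement \cite[Theorem 4.1]{Linton} of the work of Feighn and Handel \cite{FH}. It says that $A$ is an HNN extension of a finitely generated subgroup $F_0$ of the free kernel, whose stable letter $t_0$ identifies two free factors $E$ and $t_0Et_0^{-1}$ of $F_0$. We may assume that $d=\operatorname{rank}E$ is positive. By (B4), there is $k\ge1$ such that paths of length greater than $k$ in the Bass--Serre tree have trivial stabilizer.

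Put $E_m=t_0^mEt_0^{-m}$, $F_m=t_0^mF_0t_0^{-m}$, and
\[
F_{[a,b]}=F_a*_{E_{a+1}}\cdots*_{E_{b-1}}F_{b-1}.
\]
This is a free group in which each of $E_a$ and $E_b$ is a free factor. Choose $n>1+2dk(2k+1)$. Let $F=F_{[0,n]}$, $t=t_0^n$ and $A_0=\langle F,t\rangle$.

The group $F^+$ splits as a circle of groups, with vertex groups $F_0,\dots,F_{n-1}$, edge groups $E_1,\dots,E_{n-1}$, and one trivial edge group. This splitting is also $k$--acylindrical. Suppose that $H\le L\le F^+$ and $\operatorname{rank}L\le2d$. The minimal subtree $T_L$ of $L$ contains the edge with trivial stabilizer that joins the vertices of $F_0$ and $zF_{n-1}z^{-1}$.

Weidmann proved that a minimal $k$--acylindrical splitting of $L$ has at most $(2k+1)(\operatorname{rank}L-1)$ edges, once subdivision vertices are erased \cite[Theorem 1]{Weidmann}. Each resulting edge with nontrivial group consists of at most $k$ original edges. By the choice of $n$, there is $0<m<n$ such that every edge of $T_L$ of type $E_m$ has trivial stabilizer in $L$. Collapsing all the other edges shows that $L\cap B$ is a free factor of $L$, where
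\[
B=F_{[0,m]}*zF_{[m,n]}z^{-1}.
\]
Now $H$ is a free factor of $B$, hence of $L\cap B$, and hence of $L$. Since $H$ has rank $2d$, we get $L=H$.
\end{proof}

Until Section~\ref{Sec:Assemble}, assume that the second alternative holds. A \emph{sheet} is a coset in $A_0/E$ of the form $fE$ or $ftE$, with $f\in F$. The set of sheets embeds $F$--equivariantly in $F^+/H$, by $fE\mapsto fH$ and $ftE\mapsto fz^{-1}H$. If $g\notin H$, then $\langle H,g\rangle$ has rank $2d+1$ and so equals $H*\langle g\rangle$. Thus $H$ is malnormal, and $F$ acts freely on unordered pairs of distinct sheets.

Let $T$ be the Cayley tree of $F$ for a fixed basis. To each sheet $i$, assign equivariantly a subtree $T_i\subset T$ on which the stabilizer of $i$ acts cocompactly. We require $T_E$ and $T_{tE}$ to contain the unit ball about $1$. For a vertex $v$ or an edge $e$, let $I_v$ or $I_e$ be the finite set of sheets whose subtrees contain it. The common stabilizer of two sheets acts cocompactly on the intersection of their subtrees. Therefore
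\begin{equation}\label{Eq:Overlap}
\text{the trees } T_i\cap T_j,\ i\neq j,\text{ are finite and of bounded size.}
\end{equation}

\subsection{Infinitesimal motions}
For a finite set $I$ of sheets, put
\[
V_I=\Big\{a\in(\g^*)^I:\ \sum_i a_i=0\Big\}.
\]
If $\mathcal H$ is a complex vector space, we regard an element of $\g^*$ as a map $\g\otimes\mathcal H\to\mathcal H$.

\begin{lemma}\label{Lem:Cocycle}
There are a unitary representation $\mathcal H$ of $F$, an affine action of $F$ on $\g\otimes\mathcal H$ whose linear part is the tensor product with $\Ad$, and an equivariant map $i\mapsto c_i$ from sheets to $\g\otimes\mathcal H$, such that
\[
\|a\|:=\Big\|\sum_i a_i(c_i)\Big\|
\]
is a norm on every $V_{I_v}$.
\end{lemma}

\begin{proof}
By equivariance it suffices to treat $v=1$. By taking finite direct sums, it suffices to achieve $\|a\|\neq0$ for one given $a\neq0$. Write the sheets in $I_1$ as cosets $g_iH$, and extend $\Ad$ to $F^+$ by $\Ad(z)=1$.

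Let $\mathcal D$ be the division closure of $\CC[F^+]$ in the algebra of affiliated operators. It is a division ring \cite{Linnell}. By Hughes' uniqueness theorem \cite{Hughes}, it embeds over $\CC[F^+]$ in the Malcev--Neumann division ring $\mathcal M$ of series $\sum m_xx$ with well-ordered support, for a bi-invariant order on $F^+$. Jaikin-Zapirain's theorem says that, since $H$ is strictly compressed, module homomorphisms to $\mathcal D$ separate the points of the kernel of the augmentation $\CC[F^+/H]\to\CC$. See \cite[Corollary 1.4]{JZ}, and \cite[Section 3.2]{JZ} for the passage from $\mathbb Q$ to $\CC$.

Choose $\xi\in\g$ such that some $a_i(\xi)$ is nonzero. By the theorem just quoted, there is a cocycle $b\colon F^+\to\mathcal D$ that vanishes on $H$ and has $\sum a_i(\xi)b(g_i)\ne0$. After right multiplication, this sum is $1$. Compose $b$ with the equivariant map
\[
\mathcal M\to\g\otimes\mathcal M,\qquad \sum m_xx\mapsto\sum m_x\Ad(x)\xi\otimes x .
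\]
The result is a cocycle $c$ vanishing on $H$. The series $\sum a_i(c(g_i))$ is nonzero, because its coefficient at the identity is $1$. After another right multiplication, $\sum a_i(c(g_i))=1$.

This equation and the condition $c|_H=0$ form a finite linear system over $\CC[F^+]$ in the values of $c$ on a basis. The system is solvable over $\mathcal M$, hence over the division subring $\mathcal D$. The affiliated operators are the Ore localization of the group von Neumann algebra, which is contained in $\ell^2(F^+)$. Clearing denominators on the right gives a cocycle $c\colon F^+\to\g\otimes\ell^2(F^+)$ with $c|_H=0$ and $\sum a_i(c(g_i))\neq0$. Use the affine action defined by $c$, and send the sheet $gH$ to $c(g)$.
\end{proof}

\subsection{Nearly consistent densities}
For a finite set $I$ of sheets, let $Z_I=G\backslash G^I$ be the quotient by diagonal left multiplication. It is a complex manifold, with basepoint the class of $(1,\dots,1)$. Abbreviate $Z_v=Z_{I_v}$ and $Z_e=Z_{I_e}$. An element $f\in F$ maps $Z_I$ to $Z_{fI}$ by $(f\cdot g)_{fi}=g_if^{-1}$. Writing tangent vectors to $G^I$ as $(\xi_ig_i)$ identifies the cotangent space of $Z_I$ at $[g]$ with $V_I$. Replacing $g$ by $hg$ replaces each $a_i$ by $a_i\circ\Ad(h)^{-1}$.

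The \emph{spread} of a tuple in $\Omega$ is its diameter. If $\omega\in\Omega^I$ has small spread, lift its entries to nearby elements $\tilde\omega_i\in G$. For a vertex $v$, put $\zeta_v(\omega)=[(\tilde\omega_iv^{-1})_i]\in Z_I$. For an edge $(v,w)$ we have $\zeta_w(\omega v^{-1}w)=\zeta_v(\omega)$.

We write $O(\tau^\infty)$ for a quantity that is $O(\tau^m)$ for every $m$.

\begin{proposition}\label{Prop:Density}
Fix a small $\delta>0$. For all small $\tau>0$ there is an $F$--equivariant family of continuous functions $p_v\colon\Omega^{I_v}\to[0,\infty)$, where $F$ acts by relabeling coordinates, such that:
\begin{enumerate}[{\rm (P1)}]
\item $p_v=0$ on tuples of spread at least $\delta$, and $p_v\ge1$ on tuples of spread at most $\tau^{2/3}$.
\item The marginal of $p_v$ on each single coordinate is constant.
\item For an edge $e=(v,w)$, the marginals $p_{v,e}$ and $p_{w,e}$ on $\Omega^{I_e}$ satisfy
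\[
\sup_\omega\big|p_{v,e}(\omega)-p_{w,e}(\omega v^{-1}w)\big|=O(\tau^\infty).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We first extend the norms of Lemma~\ref{Lem:Cocycle} to compatible Hermitian forms on the cotangent bundles of the $Z_v$.

For $x,y\in\g\otimes\mathcal H$, let $[x,y]$ be the sesquilinear form $(a,b)\mapsto\langle a(x),b(y)\rangle$ on $\g^*$. Its adjoint is $[x,y]^*=[y,x]$. For a vertex $v$, put $x_i=c_i-c_{vE}$ and
\[
K^v_{ij}=[x_i,x_j]-\tfrac12[x_i,x_i]-\tfrac12[x_j,x_j].
\]
Then $\|a\|^2=\sum_{i\neq j}K^v_{ij}(a_i,a_j)$ on $V_{I_v}$. For an edge $(v,w)$, put $y=c_{vE}-c_{wE}$ and $u_i^{vw}=\frac12([x_i,y]-[y,x_i])$. Expanding gives
\[
(u_i^{vw})^*=-u_i^{vw}=u_i^{wv},\qquad K^w_{ij}-K^v_{ij}=u_i^{vw}+(u_j^{vw})^* .
\]
Since $F$ acts freely on unordered pairs of sheets, we can equivariantly choose a root $o$ in each nonempty tree $T_i\cap T_j$ with $i\neq j$. Define $B^v_{ij}$ at the vertices of this tree by $B^o_{ij}=\frac12K^o_{ij}$ and $B^w_{ij}=B^v_{ij}+u_i^{vw}$. Then $B^v_{ij}+(B^v_{ji})^*=K^v_{ij}$ throughout the tree. For $g\in G^{I_v}$ and $a\in V_{I_v}$, set
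\[
\gamma^v_g(a)=2\operatorname{Re}\sum_{i\neq j}B^v_{ij}\big(a_i\circ\Ad g_i,\ a_j\circ\Ad g_i\big).
\]
This descends to a smooth Hermitian form on the cotangent bundle of $Z_v$, and the family is $F$--equivariant. At the basepoint it equals $\|a\|^2$, so it is positive definite nearby. If $a$ is supported on $I_e$, where $e=(v,w)$, then $\gamma^v_g(a)$ depends only on the coordinates of $g$ in $I_e$. Moreover, since $\sum_{j\ne i}a_j=-a_i$ and $u_i^{vw}$ is skew-Hermitian,
\[
\gamma^w_g(a)-\gamma^v_g(a)=-2\operatorname{Re}\sum_iu_i^{vw}(a_i\circ\Ad g_i,\ a_i\circ\Ad g_i)=0 .
\]
So $\gamma^v$ and $\gamma^w$ induce the same form $\gamma^e$ on $Z_e$.

Let $\mathcal L_v$ and $\mathcal L_e$ be the real second order operators that contract the complex Hessian $\partial\bar\partial$ with $\gamma^v$ and $\gamma^e$. They are elliptic near the basepoints. The projection $Z_v\to Z_e$ is holomorphic, so it intertwines $\mathcal L_v$ and $\mathcal L_e$.

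In a coordinate chart about the basepoint, extend each operator to a uniformly elliptic operator on Euclidean space, with smooth coefficients that are constant outside a compact set. Run the associated diffusion from the basepoint for time $\tau$. We need three standard estimates \cite{Aronson,Friedman}. The diffusion leaves a fixed neighborhood with probability $O(\tau^\infty)$. Its density is at least a constant times $\tau^{-\dim/2}$ on the ball of radius $\sqrt\tau$. Finally, the density and its gradient are bounded by a fixed power of $1/\tau$.

Take the density on $Z_v$ with respect to the quotient Haar measure. Multiply it by a fixed smooth cutoff, with small support and equal to $1$ near the basepoint. Pull back by $\zeta_v$ to define $p_v$. We make these choices at $v=1$ and translate them. Property (P1) follows from the lower bound. Property (P2) holds because $p_v$ depends only on the relative positions of the coordinates.

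Until they leave fixed neighborhoods of the basepoints, the diffusions on $Z_v$ and $Z_w$ both project to the diffusion of $\mathcal L_e$. Hence the difference in (P3) is $O(\tau^\infty)$ in $L^1$. Its Lipschitz constant is bounded by a power of $1/\tau$, so it is also $O(\tau^\infty)$ uniformly.
\end{proof}

\section{Dodecahedral charts}\label{Sec:Charts}

This section proves Theorem~\ref{Thm:Chart}. For a subgroup of $G$ with a fixed finite generating set, an \emph{$\epsilon$--model} is a nonempty finite set $Y$, with a right action of the subgroup and a map $\mu\colon Y\to\Omega$, such that $d(\mu(ys),\mu(y)s)<\epsilon$ for every $y$ and every generator $s$. We will build $\epsilon$--models of $A_0$ for all $\epsilon>0$.

\subsection{The gluing equations}
For a free group, models come from the marriage theorem; compare \cite{Bowen}.

\begin{lemma}\label{Lem:Free}
For every $\eta>0$, a finitely generated free subgroup of $G$ has an $\eta$--model $(X,\lambda)$ with respect to a given basis. Moreover, $X$ can be taken to index a partition of $\Omega$ into sets $\Omega_x\ni\lambda(x)$ of equal measure and diameter less than $\eta$.
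\end{lemma}

\begin{proof}
Partition $\Omega$ into sets of equal measure and diameter much smaller than $\eta$. For each basis element $s$, the measures of the sets $\Omega_xs\cap\Omega_{x'}$ form a multiple of a doubly stochastic matrix. Let $s$ act by a permutation in its support.
\end{proof}

Take such a model $(X,\lambda)$ of $E$. A \emph{state} of a sheet $i\subset A_0$ is a map $x\colon i\to X$ that is equivariant for the right action of $E$. The set $X_i$ of states of $i$ has $|X|$ elements. The group $F$ acts on states by $(fx)(fa)=x(a)$.

For $v\in T_i$, choose $a(i,v)\in i$ equivariantly, with $a(E,1)=1$ and $a(tE,1)=t$. The \emph{position} of $x\in X_i$ at $v$ is
\[
\pi_v(x)=\lambda(x(a))\,a^{-1}v\in\Omega,\qquad a=a(i,v).
\]
The elements $a^{-1}v$ range over a fixed finite set. So the positions at $v$ of the states of $i$ sample a partition of $\Omega$ into sets of equal measure and diameter $O(\eta)$. For an edge $(v,w)$ of $T_i$, we also have
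\begin{equation}\label{Eq:Transport}
d\big(\pi_w(x),\ \pi_v(x)v^{-1}w\big)=O(\eta).
\end{equation}

Put $X_v=\prod_{i\in I_v}X_i$ and $X_e=\prod_{i\in I_e}X_i$. The spread of a list of states at $v$ is the spread of their positions there. For elements of $X_e$, we use the larger of the spreads at the two endpoints.

\begin{proposition}\label{Prop:Glue}
For every $\epsilon>0$ and all sufficiently small $\eta$, there is a nonzero $F$--equivariant family of weights $\nu_v\colon X_v\to\ZZ_{\ge0}$ such that:
\begin{enumerate}[{\rm (G1)}]
\item $\nu_v$ is supported on tuples of spread at most $\epsilon$.
\item The marginal of $\nu_v$ on each $X_i$ is constant.
\item For each edge $e=(v,w)$, the marginals of $\nu_v$ and $\nu_w$ on $X_e$ agree.
\end{enumerate}
\end{proposition}

\subsection{Solving the equations}
The proof of Proposition~\ref{Prop:Glue} has four steps.
\begin{enumerate}[1.]
\item If there is no solution, duality gives a positive function $\Psi$ built from functions $h_e$ on the sets $X_e$.
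\item On tuples of very small spread, $h_e$ is nearly a sum of functions of one variable. This uses the finiteness of $H_1(\Omega;\ZZ)$.
\item After subtracting these sums, a contraction argument bounds $h_e$ in terms of $\Psi$ on tuples of spread $O(\delta)$.
\item Pairing $\Psi$ with the densities of Proposition~\ref{Prop:Density} gives a contradiction.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{Prop:Glue}]
We choose $\delta$, $\tau$ and $\eta$ in that order, each small in terms of $\epsilon$ and the earlier choices. In particular, $\eta\ll\tau^2$.

The conditions form a finite rational linear system in the values of $\nu_1$. Suppose it has no nonzero nonnegative solution. By Gordan's theorem of the alternative, there are equivariant families of functions $h_e\colon X_e\to\RR$ and $b_{v,i}\colon X_i\to\RR$, where $h_e$ changes sign when $e$ is reversed and $b_{v,i}$ has mean zero, such that
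\begin{equation}\label{Eq:Psi}
\Psi_v(x):=\sum_{e\text{ leaving }v}h_e(x|_{I_e})+\sum_{i\in I_v}b_{v,i}(x_i)>0
\end{equation}
whenever $x\in X_v$ has spread at most $\epsilon$.

For a function $f$ on $X_v$ or $X_e$, let $\|f\|_s$ be the average, over the whole set, of $|f|$ times the indicator function of spread at most $s$. Put
\[
N=\|\Psi_1\|_{\tau^{2/3}}>0 .
\]
Write $\alpha\lesssim\beta$ if $\alpha\le\tau^{-c}\beta$, where $c$ does not depend on $\tau$, $\eta$, $X$ or the functions above. Constants in $O(\cdot)$ are likewise independent of these data.

Call a random list of a bounded number $m$ of states \emph{diffuse} if each value has probability $\lesssim|X|^{-m}$. Call it \emph{tight} if it is diffuse and always has spread $O(\tau)$. Sublists of a diffuse list are diffuse. A ball of radius $\tau^2$ in $\Omega$ contains the positions of a proportion $\gtrsim1$ of the states of any sheet. So a diffuse list stays diffuse when we append a state chosen uniformly from those positioned in a ball of radius at least $\tau^2$, even if the ball depends on all earlier choices. By the definition of $N$, a tight $x\in X_v$ satisfies $\EE|\Psi_v(x)|\lesssim N$.

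\begin{claim}\label{Claim:Second}
Let $i\ne j$ lie in $I_e$, and let $(x,x_i',x_j')\in X_e\times X_i\times X_j$ be tight. Let $\Delta_i$ denote the change in a function when $x_i$ is replaced by $x_i'$, and similarly for $j$. Then $\EE|\Delta_i\Delta_jh_e(x)|\lesssim N$.
\end{claim}

Remove the interior of $e$ from $T_i\cap T_j$, and let $T'$ be the component containing the initial vertex of $e$. Working outward from $e$, give each further sheet that meets $T'$ a random state, positioned within $\tau$ of $x_i$ at the first vertex where the sheet appears. By \eqref{Eq:Overlap} and \eqref{Eq:Transport}, the resulting lists are tight at every vertex of $T'$.

In $\sum_{v\in T'}\Psi_v$, the terms from edges of $T'$ cancel. Every remaining term other than $h_e$ is independent of $x_i$ or of $x_j$. Thus $\Delta_i\Delta_jh_e=\sum_{v\in T'}\Delta_i\Delta_j\Psi_v$, and the claim follows.

\begin{claim}\label{Claim:Additive}
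There are functions $f_i\colon X_i\to\RR$, for $i\in I_e$, with $\|h_e-\sum_i f_i\|_\tau\lesssim N$.
\end{claim}

Use positions at the initial vertex of $e$, and fix $i\in I_e$. For $a,a'\in X_i$, let $\theta(a,a')$ be the average of $h_e(y,a')-h_e(y,a)$ over the lists $y$ of states of the other sheets positioned within $\tau$ of $a$. Changing one entry of $y$ at a time, Claim~\ref{Claim:Second} gives
\begin{equation}\label{Eq:First}
\EE\big|h_e(y,a')-h_e(y,a)-\theta(a,a')\big|\lesssim N
\end{equation}
for every tight list $(y,a,a')$. Applying this with a common $y$, we find that for tight $(a,a',a'')$,
\begin{equation}\label{Eq:Cocycle}
\EE|\theta(a,a')+\theta(a',a)|\lesssim N,\qquad
\EE|\theta(a,a')+\theta(a',a'')+\theta(a'',a)|\lesssim N .
\end{equation}
Also $\theta(a,a)=0$. Thus $\theta$ is approximately a cocycle, and we now integrate it.

Take a maximal $\tau$--separated set in $\Omega$. For each point $q$ of this net, independently choose a random $a_q\in X_i$ positioned within $\tau$ of $q$. Join a base point of the net to $q$ by a chain of $O(1/\tau)$ net points, with steps $O(\tau)$, that follows a minimizing geodesic. Let $\Phi(q)$ be the sum of $\theta$ along the corresponding chain of states.

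If $d(q,q')=O(\tau)$, the two chains and the step from $q$ to $q'$ form a loop of bounded length. Since $H_1(\Omega;\ZZ)$ is finite, a fixed multiple of this loop bounds a sum of boundedly many uniformly Lipschitz singular triangles. After subdividing, it bounds a sum of $O(\tau^{-2})$ triangles of diameter $O(\tau)$ with vertices in the net. So \eqref{Eq:Cocycle} gives
\[
\EE|\Phi(q')-\Phi(q)-\theta(a_q,a_{q'})|\lesssim N .
\]
Define $f_i(a)=\EE[\Phi(q)+\theta(a_q,a)]$, where $q$ is a net point nearest to the position of $a$. The last estimate and \eqref{Eq:Cocycle} show that $\EE|f_i(a')-f_i(a)-\theta(a,a')|\lesssim N$ for tight $(a,a')$.

Do this for each $i$, and put $h'=h_e-\sum f_i$. By \eqref{Eq:First}, applied one coordinate at a time, $\EE|h'(x)-h'(x')|\lesssim N$ whenever the combined list $(x,x')$ is tight. Now let $x,x'$ be independent and uniform among the tuples of spread at most $\tau$. Join them by $O(1/\tau)$ random tuples, positioned within $\tau$ of equally spaced points on a geodesic in $\Omega$. Consecutive tuples form tight lists, so again $\EE|h'(x)-h'(x')|\lesssim N$. Hence $\|h'-c\|_\tau\lesssim N$ for some constant $c$. Adding $c$ to one $f_i$ proves the claim.

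\smallskip

Subtract these sums from the $h_e$, equivariantly and respecting reversal of edges. Absorb them into the $b_{v,i}$, so that $\Psi_v$ is unchanged. The means of the new functions $b_{v,i}$ at a vertex sum to zero, because each edge orbit contributes once with each sign. By moving constants among them, we make each mean zero again. We now have $\|h_e\|_\tau\lesssim N$.

\begin{claim}\label{Claim:Single}
The average of $|b_{v,i}|$ over $X_i$ is $\lesssim N$.
\end{claim}

By \eqref{Eq:Transport}, there is a fixed $c>0$ such that a tuple in $X_v$ of spread at most $c\tau$ restricts to tuples of spread at most $\tau$ on the adjacent edges. So \eqref{Eq:Psi} gives $\|\sum_ib_{v,i}\|_{c\tau}\lesssim N$. Varying only the $i$th coordinate, we get $\EE|b_{v,i}(a)-b_{v,i}(a')|\lesssim N$ for every diffuse pair of spread at most $c\tau/2$. By chaining as before, the same holds for independent uniform $a,a'\in X_i$. The claim follows because $b_{v,i}$ has mean zero.

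\begin{claim}\label{Claim:Large}
For any fixed $c$, if $\delta$ is small enough in terms of $c$ and $\epsilon$, then $\|h_e\|_{c\delta}\lesssim N$.
\end{claim}

Use the norms of Lemma~\ref{Lem:Cocycle} to identify the real tangent spaces of $Z_w$ and $Z_e$ at their basepoints with $V_{I_w}$ and $V_{I_e}$. The derivative of $Z_w\to Z_e$ becomes orthogonal projection. For each $e=(v,w)$, choose equivariantly a smooth local section $\sigma_e\colon Z_e\to Z_w$ that preserves basepoints and whose derivative is the inclusion $V_{I_e}\subset V_{I_w}$.

If $e'$ follows $e$ in a reduced path, composing $\sigma_e$ with projection gives a local map $Z_e\to Z_{e'}$. Along a path, the derivatives compose to a product of orthogonal projections. Such a product preserves the norm of $a$ only if every factor fixes $a$, and then $a$ is supported on sheets that contain the whole path. By \eqref{Eq:Overlap}, a long path lies in at most one sheet, and then $\sum a_i=0$ forces $a=0$. There are finitely many orbits of paths of each length. So there is $m$ such that all compositions of $m$ consecutive maps are uniform strict contractions near the basepoint.

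Let $x\in X_e$ be uniform among the tuples of spread at most $c\delta$. We extend it randomly into the half of $T$ that $e=(v,w)$ points toward. The point $\sigma_e(\zeta_w(\pi_wx))$ prescribes positions at $w$ for the sheets in $I_w\smallsetminus I_e$, relative to those in $I_e$. Choose their states uniformly within $\tau^2$ of these positions. Restrict to the other edges at $w$, and repeat.

Each step follows the maps above up to an error $O(\tau^2)$. For small $\delta$, the spread at depth $l$ is therefore $O(\vartheta^l\delta+\tau^2)$, with $\vartheta<1$ fixed. Thus all spreads are at most $\epsilon$, and at some depth $O(\log(1/\tau))$ they are at most $\tau$. Stop at that depth. The resulting tree has $\lesssim1$ vertices, and the tuple at each of them is diffuse. Summing \eqref{Eq:Psi} over these vertices gives
\[
h_e(x)\le\sum_{e'\text{ terminal}}|h_{e'}|+\sum_{u,i}|b_{u,i}| .
\]
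By Claim~\ref{Claim:Single} and the bound on $\|h_{e'}\|_\tau$, the right side has expectation $\lesssim N$. The same argument on the other side of $e$ bounds $-h_e(x)$. This proves the claim.

\smallskip

To finish, average $\Psi_1(x)\,p_1(\pi_1x)$ over $x\in X_1$. By (P1) and \eqref{Eq:Psi}, the result is at least $N$. On the other hand, expand $\Psi_1$. For each basis element $s$, translate the term for the edge $(1,s^{-1})$ to the edge $(s,1)$, and combine it with the term for $e=(1,s)$. This pairs $h_e$ with the difference between the marginals on $X_e$ of $p_1\circ\pi_1$ and $p_s\circ\pi_s$, where marginals are taken by averaging.

These marginals are supported on tuples of spread $O(\delta)$, and they are Riemann sums for the marginals in (P3). By (P3) and \eqref{Eq:Transport}, they differ uniformly by $O(\tau^\infty)+o(1)$, where $o(1)$ tends to $0$ with $\eta$ for fixed $\tau$. Similarly, by (P2), the mean zero function $b_{1,i}$ is paired with a constant plus $o(1)$. Claims~\ref{Claim:Single} and~\ref{Claim:Large} now give
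\[
N\le\big(O(\tau^\infty)+o(1)\big)\,\tau^{-c}N
\]
for a fixed $c$. This is false when $\tau$ is small and $\eta$ is small in terms of $\tau$.
\end{proof}

\subsection{Assembling the chart}\label{Sec:Assemble}
We turn the weights into a model, and the model into a map. Gluing weighted pieces after a further finite cover follows the pattern of \cite{Agol,Wise}.

\begin{lemma}\label{Lem:Model}
The group $A_0$ of Lemma~\ref{Lem:HNN} has an $\epsilon$--model for every $\epsilon>0$.
\end{lemma}

\begin{proof}
If $A_0$ is free, use Lemma~\ref{Lem:Free}. Otherwise, generate $A_0$ by $t$ and the basis of $F$, and apply Proposition~\ref{Prop:Glue}. Take a finite set $Y_0$ and a map $x\colon Y_0\to X_1$ whose fibers have sizes given by $\nu_1$. By (G3), for each basis element $s$ there is a permutation $y\mapsto ys$ of $Y_0$ such that $x(y)$ and $s\cdot x(ys)$ agree on the sheets through the edge $(1,s)$. This defines a right action of $F$.

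For fixed $y$, the tuples $v\cdot x(yv)\in X_v$ agree across every edge of $T$. They assign a state to every sheet, and so define a map $x^y\colon FE\cup FtE\to X$ with $x^{yf}(a)=x^y(fa)$. Put $q_0(y)=x^y(1)$ and $q_1(y)=x^y(t)$. For $a\in E$,
\[
q_0(ya)=q_0(y)a,\qquad q_1(y\cdot tat^{-1})=q_1(y)a .
\]
By (G2), all fibers of $q_0$ and $q_1$ have the same size.

By (B2), there is a finite index normal subgroup $A_1\le A_0$ such that $A_1\cap F$ acts trivially on $Y_0$. Let $F$ act diagonally on $Y=Y_0\times A_0/A_1$, and pull $q_0,q_1$ back to $Y$. The group $E$ acts on $Y$ in two ways, through $a$ and through $tat^{-1}$. In both actions, every stabilizer is $E\cap A_1$. So both have the same number of orbits over each orbit of $X$. Matching these orbits, using representatives over the same point of $X$, gives a permutation $y\mapsto yt$ of $Y$ with
\[
(y\cdot tat^{-1})t=(yt)a\quad(a\in E),\qquad q_0(yt)=q_1(y).
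\]
Thus $A_0$ acts on $Y$. Set $\mu=\lambda\circ q_0$.

For the states $x^y$, the sheets $E$ and $tE$ have positions $\mu(y)$ and $\mu(yt)t^{-1}$ at the vertex $1$. At the vertex $s$, the sheet $sE$ has position $\mu(ys)$, while $E$ has position within $O(\eta)$ of $\mu(y)s$. By (G1), $(Y,\mu)$ is an $O(\epsilon)$--model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Chart}]
Take an $\epsilon$--model of $A_0$, fix a point $y$ in it, and let $A'$ be the stabilizer of $y$. For small $\epsilon$, a lift of $\mu(y)$ to $G$ extends uniquely along the Cayley graph to lifts $g_a$ of $\mu(ya)$ with $d(g_{as},g_as)<\epsilon$. Indeed, $A_0$ is finitely presented, and the error around each relator is smaller than the injectivity radius of $\Omega$. By uniqueness, there is a homomorphism $\rho\colon A'\to\Lambda$ with $g_{ba}=\rho(b)g_a$ for $b\in A'$.

Independently of $\epsilon$, fix an equivariant smooth partition of unity $(\chi_a)_{a\in A_0}$ on a neighborhood of $U$, with compact supports. In the hyperboloid model, let $\varphi(x)$ be the point of $\HH^3$ on the ray through
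\[
\sum_a\chi_a(x)\,g_aa^{-1}x .
\]
This map is $\rho$--equivariant. On a fixed compact set, $g_a^{-1}\circ\varphi\circ a$ is the corresponding weighted average of finitely many isometries $g_a^{-1}g_{aa'}(a')^{-1}$, each within $O(\epsilon)$ of the identity. So it is $O(\epsilon)$--close to the identity in $C^2$, uniformly in $a$.

By cocompactness, $\varphi$ sends unit speed geodesics in $U$ to curves with speed $1+O(\epsilon)$ and geodesic curvature $O(\epsilon)$. Such a curve in $\HH^3$ is $(1+O(\epsilon))$--bilipschitz, and lies within $O(\epsilon)$ of the geodesic joining its ends. Since $U$ is convex, a small $\epsilon$ gives the theorem.
\end{proof}

\section{Thickenings without squares}\label{Sec:Thicken}

This section proves Theorem~\ref{Thm:Thicken}. The constants in Theorem~\ref{Thm:Chart} do not depend on $A$. This allows us to choose the width of a collar first, and to find charts on the complementary pieces afterwards.

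\subsection{Columns}
Put $\kappa=2\kappa_0+1$, with $\kappa_0$ from Lemma~\ref{Lem:Poly}, and let $L$ be the corresponding constant of Lemma~\ref{Lem:Local}. If any two points of a set can be joined within the set by at most seven geodesic segments, then the set is uniformly quasiconvex. Let $\kappa_1$ be a constant such that every such set has its closed convex hull in its $\kappa_1$--neighborhood. Put $L_1=7L+\kappa+\kappa_1$.

By (B1), $\Gamma$ has a closed quasi-Fuchsian surface subgroup. Let $C_0$ be the convex hull of its limit circle. Let $\Delta$ range over the translates of a compact convex fundamental domain for $\Gamma$. The nonempty sets $\Delta\cap C_0$ form a locally finite family of compact sets, with finitely many orbits under the stabilizer of $C_0$. So there is $\beta>0$ such that any two of them at distance less than $\beta$ intersect. Choose $r>L_1$ with
\begin{equation}\label{Eq:Radius}
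\frac{2L_1}{\cosh(r-L_1)}<\beta .
\end{equation}
The elements $g$ with $d(C_0,gC_0)\le4r$ form finitely many double cosets of the stabilizer of $C_0$, and this stabilizer is separable. Hence it lies in a finite index subgroup $\Gamma_1\le\Gamma$ such that distinct members of $\mathcal C=\Gamma_1C_0$ are more than $4r$ apart.

A \emph{column} over $C\in\mathcal C$ is a nonempty set of the form
\[
\{x\in\neb_{2r}(C):\text{ the point of $C$ nearest to $x$ lies in }\Delta\}.
\]
It is a union of geodesic segments issuing from its convex \emph{base} $\Delta\cap C$. For a nonempty closed convex set $Q$, let $Q^\sharp$ be the union of $Q$ and all the columns that meet $Q$. Let $Q^+$ be the closed convex hull of $Q^\sharp$. Any two points of $Q^\sharp$ are joined in $Q^\sharp$ by at most seven segments. Therefore
\begin{equation}\label{Eq:Envelope}
Q^+\subset\neb_{\kappa_1}(Q^\sharp),\qquad Q^+\subset\neb_{4r+\operatorname{diam}\Delta}(Q).
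\end{equation}
Let $\Sigma=\bigcup_{C\in\mathcal C}\partial\neb_r(C)$.

\begin{lemma}\label{Lem:Gap}
If $Q_1^+$ and $Q_2^+$ both come within $7L+\kappa$ of a point $x\in\Sigma$, then they intersect.
\end{lemma}

\begin{proof}
Say $x\in\partial\neb_r(C)$. By \eqref{Eq:Envelope}, there are points $x_j\in Q_j^\sharp$ within $L_1$ of $x$. They lie in $\neb_{2r}(C)$, which is covered by the columns over $C$ and meets no other column. So each $x_j$ lies in a column over $C$ that meets $Q_j$.

The segment $[x_1,x_2]$ has length at most $2L_1$ and stays at distance at least $r-L_1$ from $C$. By \eqref{Eq:Radius}, its projection to $C$ has length less than $\beta$. Hence the bases of the two columns intersect.
\end{proof}

\subsection{Patching the charts}
A \emph{region} is a component of $\HH^3\smallsetminus\Sigma$. Since $\Sigma/\Gamma_1$ is a compact embedded surface, there are finitely many $\Gamma_1$--orbits of regions. The stabilizer $A_O\le\Gamma_1$ of a region $O$ acts cocompactly on its closure.

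\begin{lemma}\label{Lem:Region}
Each $A_O$ is quasiconvex and of infinite index in $\Gamma$.
\end{lemma}

\begin{proof}
This is clear if $O$ is the interior of some $\neb_r(C)$. Otherwise, suppose that $O$ is adjacent to $\neb_r(C)$. The complement of $\neb_r(C)$ has two components, each bounded by one topological plane, and $O$ lies in one of them. So the limit set of $O$ omits a disk, and $A_O$ has infinite index.

A geodesic between points of $O$ meets the convex set $\neb_r(C)$ in at most one interval, and so must enter and leave through the plane adjacent to $O$. By cocompactness, $\neb_r(C)$ lies within bounded distance of that plane. Thus $O$ is quasiconvex, and so is $A_O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Thicken}]
Take one region $O$ in each $\Gamma_1$--orbit. Let $U_O$ be its closed convex hull, on which $A_O$ acts cocompactly. By Lemma~\ref{Lem:Region}, Theorem~\ref{Thm:Chart} gives a subgroup $A'_O$ and a chart $\varphi_O\colon U_O\to\HH^3$. By (B2), there is a finite index normal subgroup $\Gamma'\le\Gamma_1$ with $\Gamma'\cap A_O\le A'_O$ for each chosen $O$. Translate the charts by $\Gamma_1$ to one region in each $\Gamma'$--orbit, and then by $\Gamma'$ to all regions. For every region $O$ and every $g\in\Gamma'$, the charts $\varphi_{gO}\circ g$ and $\varphi_O$ now differ by an element of $\Lambda$.

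Define
\[
P_O(Q)=P\big(\varphi_O(\neb_1(Q^+)\cap U_O)\big),\qquad
D(Q)=\neb_1(Q^+)\cup\bigcup_O\big(O\cap\varphi_O^{-1}(P_O(Q))\big).
\]
This rule is $\Gamma'$--equivariant, because $\Lambda$ preserves the mirrors. Note that
\begin{equation}\label{Eq:InRegion}
D(Q)\cap O=O\cap\varphi_O^{-1}(P_O(Q)).
\end{equation}
The chart $\varphi_O$ is $2$--bilipschitz and sends convex sets to $1$--quasiconvex sets. So Lemma~\ref{Lem:Poly}(1) gives
\[
\neb_1(Q^+)\subset D(Q)\subset\neb_\kappa(Q^+).
\]
Together with \eqref{Eq:Envelope}, this proves the first conclusion.

Suppose that the sets $D_i=D(Q_i)$ form a square. By Lemma~\ref{Lem:Local}, some point $x$ is within $L$ of every $D_i\cap D_{i+1}$. If $d(x,\Sigma)\le6L$, then $Q_1^+$ and $Q_3^+$ come within $7L+\kappa$ of one point of $\Sigma$. By Lemma~\ref{Lem:Gap} they intersect, which is a contradiction.

Otherwise, the closed ball of radius $6L$ about $x$ lies in a region $O$. By \eqref{Eq:InRegion}, consecutive polyhedra $P_i=P_O(Q_i)$ intersect, and all four come within $2L$ of $\varphi_O(x)$. By Lemma~\ref{Lem:Poly}(3), two opposite ones intersect, say $P_1$ and $P_3$. By Lemma~\ref{Lem:Poly}(2), they do so at distance less than $3L$ from $\varphi_O(x)$. The chart is an open $2$--bilipschitz embedding on $O$, so $\varphi_O(O)$ contains the open ball of radius $3L$ about $\varphi_O(x)$. Now \eqref{Eq:InRegion} gives $D_1\cap D_3\neq\emptyset$, again a contradiction.
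\end{proof}

\section{Embedding the fundamental group}\label{Sec:Coxeter}

This section deduces Theorem~\ref{Thm:Main} from Theorem~\ref{Thm:Thicken}. The thickenings give an infinite graph without squares, and we need a finite quotient of it without squares. A quotient of a graph always means the simple graph whose vertices are orbits, with two orbits adjacent when they have adjacent representatives.

\subsection{Finite quotients of graphs}
The next statement collects the results on group-theoretic Dehn filling that we need.

\begin{theorem}\label{Thm:Fill}
Let $J$ be a hyperbolic, virtually compact special group, and let $\mathcal Q$ be a finite family of quasiconvex subgroups of positive height. Suppose we are given finitely many lists of data $p_i\in J$ and $S_i\subset Q_i\in\mathcal Q$, each satisfying
\[
1\notin\{p_1t_1\cdots p_4t_4:\ t_i\in Q_i\smallsetminus S_i\}.
\]
Then there is a normal subgroup $K\le J$ such that:
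\begin{enumerate}
\item $J/K$ is hyperbolic and virtually compact special.
\item The image of $\mathcal Q$ is a family of quasiconvex subgroups of smaller height.
\item For each list, $K$ contains no product $p_1t_1\cdots p_4t_4$ with every $t_i$ in $Q_i\smallsetminus(K\cap Q_i)S_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
The family $\mathcal Q$ induces a peripheral structure on $J$ for which its members are fully relatively quasiconvex. Conclusion (2) holds for all sufficiently long $\mathcal Q$--fillings with finite peripheral quotients, by Agol, Groves and Manning \cite[Appendix]{Agol}. (That reference treats one subgroup. For a family, apply it to the free product of the groups $z_QQz_Q^{-1}$ in the free product of $J$ with a free group on letters $z_Q$.) Conclusion (3) holds for all sufficiently long $\mathcal Q$--fillings, by Groves and Manning \cite[Section 6]{GM}. By the malnormal special quotient theorem \cite{Wise,AGM}, conclusion (1) holds when the filling kernels have finite index in certain finite index subgroups of the peripheral groups. The peripheral groups are residually finite, so one filling meets all these requirements.
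\end{proof}

\begin{lemma}\label{Lem:Quotient}
Let a hyperbolic, virtually compact special group $J$ act on a graph $\Gr$ without squares. Suppose that there are finitely many orbits of vertices and edges, that vertex stabilizers are quasiconvex, and that no edge joins two vertices in one orbit. Then $\Gr/J'$ has no squares for some finite index normal subgroup $J'\le J$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ consist of the stabilizers of representatives of the vertex orbits. We induct on its height. If the height is $0$, the action is proper and $\Gr$ is locally finite. By residual finiteness, there is $J'$ whose nontrivial elements move every vertex a distance greater than $4$. A square in $\Gr/J'$ would then lift to a square in $\Gr$.

Now suppose that the height is positive. Represent each orbit of oriented edges by an edge $(v,pv')$, where $v,v'$ are representative vertices and $p\in J$. Consider a cyclic sequence of four such edges $(v_{i-1},p_iv_i)$, with indices modulo $4$. There are finitely many of these sequences. Let $Q_i$ be the stabilizer of $v_i$, and put
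\[
S_i=\{t\in Q_i:\ v_{i-1}\text{ and }p_itp_{i+1}v_{i+1}\text{ are equal or adjacent}\}.
\]
A relation $p_1t_1\cdots p_4t_4=1$ with $t_i\in Q_i\smallsetminus S_i$ would give a square
\begin{equation}\label{Eq:Path}
v_0,\quad p_1v_1,\quad p_1t_1p_2v_2,\quad p_1t_1p_2t_2p_3v_3
\end{equation}
in $\Gr$. So Theorem~\ref{Thm:Fill} applies to these lists, and gives a subgroup $K$.

Suppose that $\Gr/K$ has a square. After translation, it lifts to a path of length four that begins as in \eqref{Eq:Path} and ends in $Kv_0$. Thus $p_1t_1\cdots p_4t_4\in K$ for some $t_i\in Q_i$. If some $t_i$ lay in $(K\cap Q_i)S_i$, two opposite vertices of the square would be equal or adjacent. This contradicts Theorem~\ref{Thm:Fill}(3). So $\Gr/K$ has no squares, and the inductive hypothesis applies to the action of $J/K$ on it.
\end{proof}

\subsection{The embedding}
We use the homomorphism of Haglund and Wise \cite{HW}, with the crossing graph of the hyperplanes replaced by a larger graph.

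\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Replace $\Gamma$ by the subgroup from Theorem~\ref{Thm:Thicken}. By (B1), it acts freely and cocompactly on a CAT(0) cube complex $\mathcal X$, of dimension $n$ say. Choose an equivariant quasi-isometry $\mathcal X\to\HH^3$. For a hyperplane $\h$, let $Q(\h)$ be the closed convex hull of its image. This lies within a uniform distance of the image.

Let $\Gr$ be the graph whose vertices are the hyperplanes, with $\h\neq\h'$ adjacent when $D(Q(\h))$ meets $D(Q(\h'))$. This graph is $\Gamma$--invariant and has no squares. Crossing hyperplanes are adjacent. Adjacent hyperplanes are at distance at most some $d_0$, where we use the combinatorial distance between carriers. In particular, $\Gr$ has finitely many orbits of edges. Put $d_1=n(d_0+1)$.

For hyperplanes $\h,\h'$, the set of $g$ such that $g\h'$ is adjacent to $\h$ is a finite union of double cosets of their quasiconvex stabilizers. So is the set of $g$ with $g\h'=\h$. Both sets are profinitely closed by (B3), and there are finitely many orbits of pairs at distance at most $d_1$. Hence there is a finite index normal subgroup $J\le\Gamma$ with the following property.
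\begin{enumerate}
\item[(S)] Let $d(\h,\h')\le d_1$ and $g\in J$. If $g\h'$ is adjacent to $\h$, then so is $\h'$. If $g\h'=\h$, then $\h'=\h$.
\end{enumerate}
Taking $\h'=\h$ shows that no edge joins two vertices of one $J$--orbit. By Lemma~\ref{Lem:Quotient}, there is a finite index subgroup $J'\le J$ such that the finite graph $\Gr/J'$ has no squares. Thus $W=W(\Gr/J')$ is word-hyperbolic.

Label each edge of $\mathcal X$ by the $J'$--orbit of its dual hyperplane. The label of the boundary of a $2$--cube is trivial in $W$. Fix a vertex $x_0$. Reading the labels along a path from $x_0$ to $gx_0$ defines a homomorphism $\psi\colon J'\to W$.

We claim that the label of every combinatorial geodesic is a word of minimal length. Suppose not. By the solution of the word problem in $W$, some geodesic crosses hyperplanes $\h_0,\dots,\h_m$ in succession, where $m\ge1$, the labels of $\h_0$ and $\h_m$ agree, and each label in between is adjacent to that of $\h_0$.

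Suppose inductively that $\h_1,\dots,\h_{k-1}$ are adjacent to $\h_0$ in $\Gr$, where $1\le k\le m$. Let $p$ be the vertex of the geodesic just before it crosses $\h_k$. Every hyperplane separating $p$ from the carrier of $\h_0$ is among $\h_1,\dots,\h_{k-1}$, and so is within $d_0$ of $\h_0$. A nested chain of these separating hyperplanes therefore has at most $d_0+1$ members. A pairwise crossing family has at most $n$. By Dilworth's theorem there are at most $d_1$ of them, so $d(\h_0,\h_k)\le d_1$. If $k<m$, property (S) shows that $\h_k$ is adjacent to $\h_0$, and the induction continues. At $k=m$, it shows that $\h_m=\h_0$. But a geodesic does not cross a hyperplane twice. This proves the claim.

Hence the word length of $\psi(g)$ equals $d(x_0,gx_0)$ for every $g\in J'$. Since $J'$ acts freely and cocompactly, $\psi$ is injective and is a quasi-isometric embedding. Its image is therefore quasiconvex in the hyperbolic group $W$.
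\end{proof}

\end{document}
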